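\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Genus-0 GW invariants and extremal rays]
{Gromov--Witten invariants in genus 0 and extremal rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $K$-negative extremal ray of a complex projective manifold, of any dimension, carries a non-zero genus-0 Gromov--Witten invariant, both in cohomology and in K-theory. For birational contractions this follows from a positivity theorem: the quantum volume of a fiber, defined by means of the Gamma class, is non-negative and non-decreasing for all real values of the K\"ahler parameter.
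\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Suppose that $X$ is a complex projective manifold of dimension $n$ and that $R$ is an extremal ray of its Mori cone on which $K_X$ is negative. Let $f:X\to Y$ be the contraction of $R$ (see \cite{KM}). We fix a very ample line bundle $\OO(1)$, put $H=c_1(\OO(1))$, and define $\ell>0$ by
\[
c_1(X)\cdot\beta=\ell\, H\cdot\beta,\quad \beta\in R.
\]
We write $X_{0,j,d}$ for the stack of $j$-pointed genus-0 stable maps whose class lies on $R$ and has $H$-degree $d$. The Gromov--Witten (GW) invariants of the ray are
\[
\langle\gamma_1\psi^{k_1},\dots,\gamma_j\psi^{k_j}\rangle_{0,j,d}
=\int_{[X_{0,j,d}]^{\rm virt}}\prod_i\ev_i^*(\gamma_i)\psi_i^{k_i},
\quad \gamma_i\in H^*(X).
\]
Their K-theoretic counterparts, due to Givental and Lee (see \cite{Gi2,Le}), are
\[
\langle E_1,\dots,E_j\rangle^K_{0,j,d}
=\chi\Big(\OO_{\rm virt}\otimes\bigotimes_i\ev_i^*E_i\Big),\quad E_i\in K(X).
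\]

\subsection{Non-vanishing}
According to Mori, $R$ contains the class of a rational curve. The moduli spaces may however have excess dimension, and then their virtual classes have no evident sign. The problem of whether GW theory detects the extremal rays goes back to Ruan \cite{Ru1}. Our main result solves it in all dimensions.

\begin{theorem}\label{t1}
a) There are subvarieties $Z_1,Z_2\subset X$ and $d\geq1$, such that
\[
\langle[Z_1],[Z_2]\rangle_{0,2,d}\neq0.
\]

b) Suppose that $f$ is birational, and let $F$ be a component of maximal dimension of a positive-dimensional fiber. Then for infinitely many $d$ there is a non-zero invariant $\langle[F],\gamma\psi^j\rangle_{0,2,d}$, where $\gamma$ is an algebraic class.
\end{theorem}

Ruan treated surfaces and threefolds, where the contractions are classified. Part a) for contractions of fiber type follows from the work of Koll\'ar and Ruan \cite{Ko,Ru2}. If the pullback of an ample class of $Y$ satisfies the hard Lefschetz theorem, then the minimal curves move in the expected dimension and can be counted directly (see \cite{Wi2} and \cite{Ti}, Lemma 6.1). In Theorem \ref{t1} the contraction may be divisorial or small, and nothing is assumed about its fibers or about the singularities of $Y$. On the other hand, our proof gives no bound for $d$.

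\begin{corollary}\label{c1}
Let $\omega$ be an ample class and $t\geq0$. Then $\omega+tK_X$ is nef if and only if it is non-negative on all curve classes with a non-zero two-point genus-0 invariant. If $X$ is Fano, these classes span the Mori cone. In particular, a symplectic deformation equivalence between Fano manifolds identifies their Mori cones.
\end{corollary}

For deformations of the complex structure the last statement is a theorem of Wi\'sniewski \cite{Wi1}.

\subsection{Quantum K-theory and its hierarchy}
The K-theoretic invariants deform the Euler pairing and the tensor product of $K(X)$ to a pairing $G$ and a product $\bullet$. Milanov and Tonita \cite{MT} proved that genus-0 quantum K-theory is governed by an integrable hierarchy. Its Poisson bracket is the hydrodynamic bracket of $G$, and its primary flows are $\partial_{E}v=E\bullet\partial_xv$, $E\in K(X)$. When the Novikov variables vanish, the hierarchy depends only on the ring $K(X)$ with its Euler pairing. Since $R$ is extremal, we may set to $0$ just the Novikov monomials that are not on $R$. We call this the restriction to $R$.

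\begin{corollary}\label{c2}
For $Z_1,Z_2$, and $d$ as in Theorem \ref{t1} we have $\langle\OO_{Z_1},\OO_{Z_2}\rangle^K_{0,2,d}\neq0$. The restrictions to $R$ of the Poisson bracket and of the primary flows of the hierarchy both depend non-trivially on the Novikov variable.
\end{corollary}

\subsection{The quantum volume of a fiber}
Let $f$ be birational, let $X_o=f^{-1}(o)$ be a fiber of positive dimension, and let $F\subset X_o$ be a component with $\dim F=\dim X_o$. Recall the Gamma class $\widehat\Gamma_X=\prod\Gamma(1+x_i)$, where $x_i$ are the Chern roots of $T_X$ (see \cite{Ir}). Put
\begin{equation}\label{Z}
Z_F(\tau)=\int_Fe^{\tau H}\widehat\Gamma_X+\sum_{d=1}^\infty e^{-d\tau}
\Big\langle[F],\frac{e^{\tau H}\widehat\Gamma_X}{-1-\psi}\Big\rangle_{0,2,d}.
\end{equation}

\begin{theorem}\label{t2}
The series \eqref{Z} converges for all $\tau$, and
\[
Z_F(\tau)\geq0,\quad Z_F'(\tau)\geq0,\qquad\forall\tau\in\mathbb{R}.
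\]
\end{theorem}

The first term of \eqref{Z} is a non-constant polynomial, so it cannot satisfy both inequalities by itself. This is the source of Theorem \ref{t1}.

Heuristically, $Z_F$ is the equivariant volume of the space of holomorphic discs centered on $F$. This point of view is due to Givental \cite{Gi1} (see also \cite{GLO}). We prove that $Z_F$ is a limit of volumes of finite-dimensional effective cycles built from $k$-jets. Passing to $k$-jets shifts $\tau$ by $\ell\log k$, which is why all real $\tau$ are reached. The logarithm was discovered by Demailly \cite{De}. Jets and discs were recently used in \cite{DGG,LSWZ} to construct rational curves, whereas here we need their virtual count.

The closure of the space of jets contains approximate discs that need not be close to exact ones. We remove their contribution by a degeneration, after which every approximate disc can be corrected. The terms of degree $d$ are then estimated, uniformly in $k$, in Drinfeld's finite-dimensional model of the space of arcs \cite{Dr}.

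\subsection{Example: a $(-1)$-curve}
Let $X$ be the blowup of $\PP^2$ at a point, $F$ the exceptional curve, and $H\cdot F=1$. Put $Q=e^{-\tau}$. The quantum differential equation gives
\[
Z_F(\tau)=\sum_{d=0}^\infty\frac{Q^d}{d!}\Big(\tau+\Gamma'(1)+\sum_{j=1}^d\frac1j\Big)
=\int_0^\infty\frac{e^{-s}\,ds}{s+Q}.
\]
Every term of the series is negative for $\tau\ll0$, while the sum is positive and increasing.

\section{Spaces of discs}\label{discs}

In Sections \ref{discs}--\ref{global} we keep the assumptions of Theorem \ref{t2}. The letter $C$ denotes various constants. They, and the constants implied in $O(d)$, do not depend on the integers $d$, $k$, and $A$ introduced below.

\subsection{Equivariant multiplicities}
Let the circle act on a complex space, and let $Z$ be an invariant cycle whose fixed points lie in a closed subset $\Sigma$ of the fixed locus. By the localization theorem, the equivariant class of $Z$ comes from a unique element of $H_*^{BM}(\Sigma)[z,z^{-1}]$. We denote its value at $z=1$ by $\mu(Z)$. It depends only on the germ of $Z$ along $\Sigma$. If $\sE$ is a bundle with Chern roots $x_i$, then $\sE z^j$ is the same bundle with weight $j$, and $e(\sE z^j)=\prod(x_i+j)$.

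The class $\mu$ commutes with proper pushforward and is constant in flat families. Under pullback by a smooth map which identifies the fixed loci, it is divided by the Euler class of the relative tangent bundle. Our $\Sigma$ will be an affine bundle over $X_o$, so we identify $H_*^{BM}(\Sigma)$ with $H_*(X_o)$ and fix a norm on this space. Note that a subvariety $Z\subset\Sigma$ satisfies $\|[Z]\|\leq C\deg Z$.

\begin{lemma}\label{groebner}
Let $S$ be an affine variety and let $Z$ be an effective cycle in $S\times\CC^M$, invariant under a torus acting diagonally on $\CC^M$. Then $Z$ degenerates equivariantly to $\sum_IZ_I\times\CC^I$, where $\CC^I$ are the coordinate subspaces and $Z_I$ are effective cycles supported in $Z\cap(S\times0)$. Moreover, $\deg Z_I$ is at most the degree of the map $\phi_I:Z\to\CC^{\dim Z}$ given by the coordinates in $I$ and by $\dim Z_I$ general linear functions on $S$.
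\end{lemma}
\proof
Let us deform successively to the normal cones of the $M$ coordinate hyperplanes. The result is invariant under $(\CC^*)^M$, so it has the required form. The degree of $\phi_I$ can only drop in the limit, because isolated solutions persist in a flat family.
\qed

By a {\em system of size $O(d)$} we mean $O(d)$ equations of bounded degree in $O(d)$ variables. By B\'ezout's inequality (see \cite{Fu}, Section 12.3), imposing such a system multiplies the sum of the degrees of the irreducible components by at most $C^d$. A congruence between polynomials in $t$ is regarded as a system in their coefficients and in the coefficients of the quotient.

\subsection{Equations and a lifting lemma}
Let us choose an affine neighborhood $Y^\circ\subset\CC^r$ of $o=0$, such that $c_1(X)=\ell H$ in the rational cohomology of $X^\circ=f^{-1}(Y^\circ)$. This is possible by the contraction theorem. The bundle $\OO(1)$ gives a closed embedding $X^\circ\subset\PP^{N-1}\times\CC^r$. Since $f$ is birational, $\OO(-1)$ has a non-zero section $p$ on $X^\circ$. It vanishes on all complete curves, hence on $X_o$. Let
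\[
W\subset(\CC^N\setminus0)\times\CC^r\times\CC
\]
be the graph of $p$ over the punctured cone of $X^\circ$. We assign to the coordinates $x,y,p$ the {\em charges} $1,0,-1$. The ideal of the manifold $W$ is generated on $\{x\neq0\}$ by polynomials $\Phi=(\Phi_1,\dots,\Phi_c)$ of the same charge $a\geq1$. The tangent bundle $T_W$ descends to $X^\circ$. Let us fix $b\geq2a+4$, such that $T_W\otimes\OO(b-a)$ is globally generated.

It is convenient to write $x=g\xi$, where $\xi\in\CC^N$ has charge $1$ and $g$ is a matrix of charge $0$. Put
\[
\eta=(g,y,p),\quad\eta_0=(1,0,0),\quad\Phi(\xi,\eta):=\Phi(g\xi,y,p).
\]
Let $\Lambda$ be the ring of formal power series in $\pi$ whose coefficients are functions holomorphic near the disc $|t|\leq1$. It is a regular Noetherian ring of dimension $2$. We denote by $(\xi)$ the ideal generated by the entries of $\xi$.

\begin{lemma}\label{lift}
Suppose that $\xi$ and $\eta$ have entries in $\Lambda$, that $\xi\not\equiv0$ mod $\pi$, and that $g$ is invertible. If the entries of $\Phi(\xi,\eta)$ lie in $t^k\pi^i(\xi)^b$, where $i\geq1$, then there is $\zeta$ with entries in $\pi^i(\xi)^{b-a-2}$, such that $\Phi(\xi,\eta-t^k\zeta)=0$.
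\end{lemma}
\proof
Let us blow up closed points of $\operatorname{Spec}\Lambda$ until $(\xi)$ generates an invertible ideal $\mathcal L$. On the resulting surface $H^1(\OO)=0$ and $H^2$ of every coherent sheaf vanishes. Hence globally generated sheaves have no $H^1$.

Put $\mathcal E=\mathcal L^{\oplus N}\oplus\OO^r\oplus\mathcal L^{-1}$ and $J_i=t^k\pi^i\mathcal L^{b-a}$. Then $w=(g\xi,y,p)$ is a section of $\mathcal E$ whose first component has no zeros, and $\Phi(w)\in J_i\mathcal L^a$. Since $W$ is smooth, locally there are $w'\in J_i\mathcal E$ with $\Phi(w-w')\in J_i^2\mathcal L^a$. They form a torsor under an extension of $w^*T_W\otimes J_i/J_i^2$ by $J_i^2\mathcal E$. Both sheaves are globally generated, so a global $w'$ exists. As $J_i^2\subset J_{i+1}$, we can iterate, and the corrections converge $\pi$-adically.

Finally, $H^0(\mathcal L^j)$ is the integral closure of $(\xi)^j$. It is contained in $(\xi)^{j-1}$ by the Brian\c con--Skoda theorem \cite{LS}. Thus the corrections of $y$ and $p$ lie in $t^k\pi^i(\xi)^{b-a-2}$. The correction of $x$ lies in $t^k\pi^i(\xi)^{b-a}$, so it comes from a correction of $g$ of the required form.
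\qed

\subsection{A finite-dimensional model}\label{model}
Let $S$ be the affine variety of pairs $s=([x_*],[\sigma])\in\PP^{N-1}\times\check\PP^{N-1}$ with $\sigma(x_*)\neq0$, and let $\Sigma\subset S$ be the preimage of $X_o$. We normalize $\sigma(x_*)=1$. Over $S$, a variable of charge $\chi$ takes values in $\OO(\chi)$. Thus $\eta$ takes values in $\mathsf V=\OO^{N^2+r}\oplus\OO(-1)$.

On $\Sigma$ the map $d_\eta\Phi(x_*,\eta_0):\mathsf V\to\OO(a)^c$ has constant rank. Its image $\sN$ is the normal bundle of $W$, and its kernel $\sT$ has the K-class
\begin{equation}\label{T}
\sT=\mathsf V-\sN=T_X-\OO(1)^N+\OO^{N^2+1}.
\end{equation}
Since $\Sigma$ is affine, we can choose a projection $\OO(a)^c\to\sN$ and a splitting $\mathsf V=\mathsf V_T\oplus\mathsf V_N$, such that $\mathsf V_T\subset\OO^{N^2+r}$, $\mathsf V_N\supset\OO(-1)$, and $\mathsf V_N\to\sN$ is an isomorphism. These data extend to an affine \'etale neighborhood of $\Sigma$, which from now on replaces $S$. In order to speak of coordinates and degrees, we realize all bundles as summands of trivial ones.

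Let $\Phi^{\sN}$ be the projection of $\Phi$. Write $\eta=\eta_0+\eta_T+\eta_N$ and put $\delta=\det(\partial\Phi^{\sN}/\partial\eta_N)$. For $s\in\Sigma$ the entries of $\Phi$ and of $\Phi^{\sN}$ generate the same ideal near $(x_*,\eta_0)$. Therefore
\begin{equation}\label{link}
\delta'\,\Phi=\mathsf M\,\Phi^{\sN}
\end{equation}
for some matrix $\mathsf M$ and some $\delta'$, polynomial and homogeneous in $(\xi,\eta)$, with $\delta'(x_*,\eta_0)\neq0$ on $\Sigma$. Shrinking $S$, we assume that $\delta\delta'(x_*,\eta_0)$ is invertible.

Let us fix $d\geq1$ and $k\geq2ad$. We consider
\[
\xi(t)=x_*t^d+\sum_{j<d}\xi_jt^j,\quad P(t)=\sigma(\xi(t)),
\]
together with functions $\eta(t)$ and $E(t)\in\sN$, with $\eta(0)=\eta_0$, in the Banach space of power series absolutely convergent for $|t|\leq1$. Let $\mathcal D^k$ be the germ along $\Sigma=\{\xi=x_*t^d,\eta=\eta_0,E=0,s\in\Sigma\}$ of the space of solutions to
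\[
\Phi^{\sN}(\xi,\eta)=t^kE .
\]
By \eqref{link}, the subspace $\mathcal D=\{E=0\}$ consists of the {\em exact discs}, i.e., the solutions to $\Phi=0$. The circle acts by rotating $t$. The coefficient of $t^j$ in a variable of charge $\chi$ has weight $j-\chi d$, and the one in $E$ has weight $k+j-ad$.

Let $q_1(t)$ be the Weierstrass polynomial of $\delta\delta'(\xi,\eta)$. Put
\[
\theta=tP^b\delta',\quad q=tP^bq_1,\quad m=3\deg q-1=O(d),
\]
and divide with remainder:
\[
\eta_T=\bar\eta_T+q^3\eta_T',\quad E=\bar E+q^3E',\quad\eta_N=\bar\eta_N+q^2\eta_N'.
\]
Let $B^k$ be the affine scheme with coordinates $(s,\xi,q_1,\bar\eta_T,\bar\eta_N,\bar E)$, where $\bar\eta=\eta_0+\bar\eta_T+\bar\eta_N$ satisfies $\bar\eta(0)=\eta_0$, defined by
\begin{equation}\label{drinfeld}
\delta\delta'\equiv0\ \ ({\rm mod}\ q_1),\qquad
\theta\operatorname{adj}\Big(\frac{\partial\Phi^{\sN}}{\partial\eta_N}\Big)
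(\Phi^{\sN}-t^k\bar E)\equiv0\ \ ({\rm mod}\ q^3).
\end{equation}
Here all polynomials are evaluated at $(\xi,\bar\eta)$. Put $B=B^k\cap\{\bar E=0\}$. It is defined by a system of size $O(d)$ independent of $k$. All coordinates except $s$ have non-zero weights. At a fixed point the left side of the second congruence has degree at most $\deg q$, so it vanishes. Hence the fixed locus of $B^k$ is $\Sigma$. The next lemma is Drinfeld's argument \cite{Dr}.

\begin{lemma}\label{product}
As germs along $\Sigma$, we have $\mathcal D^k=B^k\times\{(\eta_T',E')\}$ and $\mathcal D=B\times\{\eta_T'\}$.
\end{lemma}
\proof
The first congruence says that $q_1$ is the Weierstrass polynomial. Let us expand the equation of $\mathcal D^k$ in $\eta_N'$ and multiply it by $\theta\operatorname{adj}(\partial\Phi^{\sN}/\partial\eta_N)$ evaluated at $\eta_N'=0$. We get the equivalent equation
\begin{equation}\label{newton}
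\theta\operatorname{adj}(\partial\Phi^{\sN}/\partial\eta_N)(\Phi^{\sN}-t^kE)\big|_{\eta_N'=0}
+q^2\theta\delta\,\eta_N'+q^4O(\eta_N'^2)=0,
\end{equation}
in which $\theta\delta$ is $q$ times a unit. The first term is divisible by $q^3$ precisely when the second congruence holds. In that case we divide by $q^3$ and find a unique small $\eta_N'$ by the implicit function theorem.
\qed

\subsection{Discs and stable maps}
Let us consider the locus in $B$ where $P(0)\neq0$ and $[\xi(0)]\in F$. Let $V^\circ$ be its open subset where the vector $\xi(t)$ has no zeros. We denote by $V$ the closure of $V^\circ$ and by $V'$ the closure of the rest of the locus. Here and below, components that do not meet $\Sigma$ are discarded. Put
\[
v_d=\dim\Sigma+\ell d+m\rk\sT,\qquad
I_d=\ev_{2*}\Big(\frac{\ev_1^*[F]\cap[X_{0,2,d}]^{\rm virt}}{-1-\psi_2}\Big)\in H_*(X_o),
\]
where $[F]$ is regarded as a class with support in $F$.

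\begin{proposition}\label{exact}
a) Every component of $V$ has dimension $v_d$, and $\dim V'\leq v_d-\ell$.

b) We have $\mu(V)\prod_{j=1}^me(\sT z^j)=I_d$.
\end{proposition}
\proof
Given a point of $\mathcal D$, write $x=g\xi$ and $\sigma(x)=\upsilon P'$, where $P'$ is monic of degree $d$ and $\upsilon$ is a unit. Let $u=([x],y)$ be the corresponding disc in $X^\circ$. The map $(\xi,g)\mapsto(x,g|_{\ker\sigma})$ is a local isomorphism. Hence $\mathcal D$ is the product of a space of triples $(\sigma,P',u)$ and of the space of the free parameters $\upsilon/\upsilon(0)$ and $g|_{\ker\sigma}$.

Pairs $(x',\sigma)$ with $x'\in X^\circ$ and $\sigma(x')\neq0$ form an affine variety, so there are charts $\varphi$ from neighborhoods of $x'$ to $T_{x'}X$, holomorphic in the pair. Given $\sigma$ and an almost constant loop $u|_{|t|=1}$, there is a unique nearby $x'$ for which $\varphi\circ u$ has mean value $0$. Let $\epsilon(t)$ be the positive Fourier part of $\varphi\circ u$. For $M\gg d$, let us require that $\epsilon$ and the free parameters be polynomials of degree at most $M$. To first order this says that the modes of $\eta_T'$ of weight $>M$ vanish. By Lemma \ref{product}, the resulting slice is smooth over $B$, with relative tangent bundle $\sum_{m<j\leq M}\sT z^j$.

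Let $\QQ$ be the germ of the space of triples $(\sigma,P',u)$, where $u$ is an almost constant loop, $\deg\epsilon\leq M$, and the functions $P'x/\sigma(x)$ and $y$ extend holomorphically to the disc. It is finite-dimensional, since it is embedded by $x',\sigma,\epsilon,P'$, and the polar part of $x/\sigma(x)$. The zeros of the vector $P'x/\sigma(x)$ will be called base points. Let $\QQ_0$ be the locus without base points where $u(0)\in F$. For $i\geq1$ let $\QQ_i$ be the locus where $u(0)\in X_o$ and there are $i$ base points, counted with multiplicity, all mapped by $u$ to $\{p=0\}$.

Up to the free parameters, the preimage of $V$ in the slice is $\overline{\QQ}_0$. The preimage of the locus defining $V'$ lies in $\bigcup_{i\geq1}\QQ_i$, because the coordinate $p(t)$ is holomorphic and has charge $-1$. In view of \eqref{T}, it is enough to prove that
\begin{equation}\label{Qdim}
\dim\QQ_i\leq\dim\Sigma+\ell(d-i)+nM,
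\end{equation}
with equality at every point for $i=0$, and that
\begin{equation}\label{Qmu}
\mu(\overline{\QQ}_0)\prod_{j=1}^Me(T_Xz^j)=I_d .
\end{equation}

Let us glue $X^\circ\times\{|t|<2\}$ to the product of a small ball in $T_{x'}X$ with $\{1/2<|t|\leq\infty\}$ by $(c,t)\mapsto(\varphi^{-1}(c+\epsilon(t)),t)$. We get a smooth family of complex manifolds over $\PP^1$ with parameters $(x',\sigma,\epsilon)$. The disc $u$ extends to a section passing through $c=0$ at $t=\infty$. If there are $i$ base points, its normal bundle $\mathcal N$ has degree $\ell(d-i)$. Choose vector fields on $X^\circ$, with poles of order at most $C$ along $\sigma=0$, which form a basis at $x'$. Multiplied by $P'^C$, they define a subsheaf $\OO(-Cd)^n\subset\mathcal N$. Therefore, for fixed $\sigma$, the sections form a manifold with tangent space $H^0(\mathcal N(M\infty))$, of dimension $\ell(d-i)+n(M+1)$, on which the jet of order $M-Cd$ at $t=0$ is a submersion.

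If $u$ is not contained in $\{p=0\}$, there are finitely many choices for the base points. The discs contained in $\{p=0\}$ have codimension tending to infinity with $M$, so they do not affect the estimate. Since $\dim F=\dim X_o$, we get \eqref{Qdim}.

Let $\mathcal M$ be the space of stable sections of our family, of total degree $d$, passing through $c=0$ at $t=\infty$ and with a marked point over $t=0$. Replacing the bubbles by base points defines a proper map from an open subset of $\mathcal M$ to $\QQ$. We use the equivariant virtual class of $\mathcal M$ relative to the parameters (see \cite{BF}, and \cite{Si} for the analytic setting). Let us cap it with $\ev^*[F]$ and push it to $\QQ$. The bubbles lie in the fibers of $f$ and in $\{p=0\}$, so the result is supported on $\bigcup_i\QQ_i$. Over $\QQ_0$ the space $\mathcal M$ is unobstructed and $\ev$ is a submersion. Since $\ell>0$, the estimate \eqref{Qdim} implies that the result is $[\overline{\QQ}_0]$.

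Restricting the virtual class to $\epsilon=0$ multiplies $\mu$ by $\prod_{j\leq M}e(T_Xz^j)$. For $\epsilon=0$ we get an open part of the algebraic space of based stable maps to $X^\circ\times\PP^1$. Its fixed locus consists of constant sections with a two-pointed bubble of degree $d$ at $t=0$. The virtual normal bundle is the smoothing of the node, with Euler class $-1-\psi_2$. Formula \eqref{Qmu} follows by virtual localization \cite{GP}.
\qed

\section{Approximate discs}

\subsection{The degeneration}
Let $\sU=\operatorname{Sym}^b(\CC^N)^*\otimes\OO(a-b)^c$ be the bundle of vector-valued forms of degree $b$. We introduce variables $\Psi(t)\in\OO(a)^c$ and $U(t)\in\sU$, taken modulo $P^b$, and impose the conditions
\begin{equation}\label{local}
[\xi(0)]\in F,\qquad
\Phi(\xi,\eta)\equiv t^k\big(\lambda\Psi+U(\xi)\big)\ \ ({\rm mod}\ t^kP^b).
\end{equation}
The parameter $\lambda$ has weight $0$, so the weights of $\Psi$ and $U$ are shifted by $k$, like those of $E$. Let us describe the limit as $\lambda\to0$ over the open set $P(0)\neq0$.

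Let $\ZZ$ be the limit cycle of the family
\[
\Phi(\xi,\eta)\equiv\lambda\Psi+U(\xi)\ \ ({\rm mod}\ P^b),\quad\lambda\neq0,
\]
in which $\eta$ is also taken modulo $P^b$. It does not depend on $k$, and $\deg\ZZ\leq C^d$. Where $\xi$ has no zeros the family is smooth, because $U\mapsto U(\xi)$ is surjective. This locus gives one component $\ZZ^\circ$, of multiplicity $1$, on which $\Psi$ is arbitrary. On all other components $\xi$ has a zero.

If $P(0)\neq0$, the congruence \eqref{local} splits into independent congruences modulo $t^k$ and $P^b$. The first one defines a smooth fibration over $\{[\xi(0)]\in F\}$. The second one is the above family, with $t^k\Psi$ and $t^kU$ in place of $\Psi$ and $U$. That family is $GL_N$-equivariant, hence locally trivial over $[\xi(0)]\in\PP^{N-1}$. Therefore the limit is the locus
\begin{equation}\label{limit}
P(0)\neq0,\quad[\xi(0)]\in F,\quad\Phi\equiv0\ ({\rm mod}\ t^k),\quad
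(s,\xi,\eta,t^k\Psi,t^kU)\in\ZZ,
\end{equation}
with the multiplicities of $\ZZ$. By \eqref{link}, the third condition reads $\delta\mathsf M\bar E\equiv0$ mod $q_1$ on $\mathcal D^k$. So the closure of \eqref{limit} is the pullback of an algebraic cycle
\[
\HH_d\subset B^k\times\{(\Psi,U)\}.
\]

\begin{proposition}\label{approx}
Put $\rho=\dim\HH_d-v_d$.

a) We have $\|\mu(\HH_d)\|\leq C^d\,d^{-v_d}k^{-\rho}$ for all $k\geq2ad$.

b) If $d$ is fixed, then $k^\rho\mu(\HH_d)\to\mu(V)$ as $k\to\infty$.
\end{proposition}

The proof occupies the rest of this section. We treat one reduced component $\ZZ_\alpha$ of $\ZZ$ at a time, and denote by $\HH_\alpha$ the corresponding part of $\HH_d$. Let $\KK$ be the normal cone of $\{\bar E=\Psi=U=0\}$ in $\HH_\alpha$. It is a cone over a subset of $B$, and $\mu(\HH_\alpha)=\mu(\KK)$.

\subsection{Comparison with exact discs}\label{compare}
Let $\HH'$ be the closure of the set of $(\mathbf b,\zeta,\Psi,U)$, where $\mathbf b\in V\cup V'$, $P(0)\neq0$, $\zeta$ is a $\mathsf V$-valued polynomial of degree at most $m$, and
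\begin{equation}\label{Hprime}
(s,\xi,\bar\eta+t^k\zeta,t^k\Psi,t^kU)\in\ZZ_\alpha .
\end{equation}
Its irreducible components $\HH'_j$ may have different dimensions. Let $\KK_j'$ be their normal cones along $\{\zeta=\Psi=U=0\}$.

A point $\mathbf b$ near $\Sigma$ and a small polynomial $\eta_T'$ of degree $<k$ determine an exact disc $\tilde\eta$. The formula $\eta=\tilde\eta+t^k\zeta$ defines a holomorphic map $\HH'\times\{\eta_T'\}\to\HH_\alpha$. It extends to a map $\mathfrak H'\to\mathfrak H$ between the deformations to the normal cones of $\{\eta_T'=\zeta=\Psi=U=0\}$ and $\{\bar E=\Psi=U=0\}$. On the special fibers it does not depend on $\eta_T'$, and it is given by
\begin{equation}\label{conemap}
\KK_j'\to\KK,\qquad\bar E=d_\eta\Phi^{\sN}(\xi,\eta_{\mathbf b})\,\zeta\ \ ({\rm mod}\ q^3),
\end{equation}
where $\eta_{\mathbf b}$ is the exact disc with $\eta_T'=0$. Note that $\eta_{\mathbf b}$ mod $q^3$ is determined by \eqref{newton} mod $q^4$. Hence \eqref{conemap} is a rational map defined by a system of size $O(d)$.

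\begin{lemma}\label{degree}
Let $\phi:\KK\to\CC^{\dim\KK}$ be a linear projection. Let us complete its pullback to $\KK_j'$ to a map $\phi_j:\KK_j'\to\CC^{\dim\KK_j'}$ by general linear functions of $\zeta$. Then $\deg\phi\leq\sum_j\deg\phi_j$, where the sum is over $j$ with $\dim\KK'_j\geq\dim\KK$.
\end{lemma}
\proof
We first show that arcs lift. Take an arc in $\mathfrak H$, centered on $\KK$ over a point near $\Sigma$, whose generic point satisfies \eqref{limit}. Let the deformation parameter restrict to $\pi^i$. Setting $\eta_T'=E'=0$ we get a pair $(\xi,\eta)$. It has entries in $\Lambda$, because $\eta_N$ solves an algebraic equation whose Jacobian is invertible for $|t|=1$. Both $E$ and $U$ are divisible by $\pi^i$, and $t^{-k}\Phi\equiv U(\xi)$ mod $P^b$. Since $P\in(\xi)$, we get $\Phi\in t^k\pi^i(\xi)^b$. Lemma \ref{lift} gives an exact disc $\tilde\eta=\eta-t^k\zeta$, with $\zeta$ divisible by $\pi^i$.

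Let $\tilde q$ be the polynomial $q$ of $\tilde\eta$. Let us replace $\zeta_T$ by its remainder modulo $\tilde q^3$ and solve \eqref{newton} again. This changes $\tilde\eta$ by a multiple of $t^k\pi^i$, and $\tilde\eta_T'$ becomes a polynomial of degree $<k$ divisible by $\pi^i$. Next, keeping $\tilde\eta$, let us replace $\zeta$ by its remainder modulo $q^3$. This changes $\eta$ by a multiple of $t^kq^3$, which does not affect its image in $B^k$. We have obtained a formal lift of the arc to $\mathfrak H'$. A convergent lift exists by Artin's theorem \cite{Ar}.

Near a general point $\kappa$ of a component of $\KK$, the normalization of $\mathfrak H$ is a disjoint union of smooth branches. The multiplicity of $\KK$ is the sum of the vanishing orders of the deformation parameter on them. Since general arcs lift, the special divisor of each branch is dominated by a divisor of the normalization of $\mathfrak H'$ lying over that branch, along which the vanishing order is at least as large. Therefore the multiplicity of $\KK$ at $\kappa$ is at most the number of irreducible components of the fibers of the maps \eqref{conemap} over $\kappa$, counted with the multiplicities of $\KK_j'$. Each of these components contains a point at which the added functions of $\zeta$ take prescribed general values. The inequality concerns the general fibers of algebraic maps, so it holds on a Zariski open subset of $\KK$. It remains to sum over a general fiber of $\phi$.
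\qed

\subsection{The uniform estimate}
Let us apply Lemma \ref{groebner} to $\KK$. Suppose that $i$ of the components of $\phi_I$ are functions on $B$, the others being coefficients of $\bar E,\Psi,U$. We claim that
\begin{equation}\label{bezout}
\deg\phi_I\leq C^d\,(k/d)^{v_d-i}\deg\ZZ_\alpha .
\end{equation}
By Lemma \ref{degree}, and since degrees can only drop under degeneration, it suffices to bound the number of isolated points in general fibers of the corresponding maps on $\HH'$. There are $O(d)$ maps to consider, one for each value of $\dim\HH'_j$.

The $i$ equations on $B$ cut out in $V\cup V'$ a set of dimension at most $v_d-i$ and degree at most $C^d$, by Proposition \ref{exact}. The integer $k$ enters \eqref{Hprime} only through the remainder $\Theta$ of $t^k$ modulo $P^b$. Let $\varrho$ be the quotient of $t^{(b+1)d}$ by $P^b$. If $\deg\Theta_1<bd$ and $j\leq d$, the quotient of $t^j\Theta_1$ by $P^b$ is the polynomial part of $t^{j-(b+1)d}\Theta_1\varrho$. Iterating, we see that $\Theta$ is a polynomial of degree $O(k/d)$ in the coefficients of $P$ and $\varrho$. Since $\varrho$ is defined by a system of size $O(d)$, the graph of $\Theta$ over our set has degree at most $C^d(k/d)^{v_d-i}$. On this graph it remains to impose membership in $\ZZ_\alpha$ and a system of size $O(d)$. This proves \eqref{bezout}.

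There are $O(d)$ coordinates, and each weight occurs a bounded number of times. Hence the weights of any $i'$ coordinates of $B$ other than $s$ have product at least $C^{-d}d^{i'}$ in absolute value. The weights of $\bar E,\Psi,U$ are at least $k/2$. So the term of $\mu(\KK)$ indexed by $I$ is bounded by
\[
C^d(k/d)^{v_d-i}\,d^{-i}\,k^{-(v_d+\rho-i)}\deg\ZZ_\alpha
=C^dd^{-v_d}k^{-\rho}\deg\ZZ_\alpha .
\]
Summing over the $2^{O(d)}$ subsets $I$ and over the components of $\ZZ$ with their multiplicities, we get part a) of Proposition \ref{approx}.

\subsection{The limit}
Let us fix $d$. If $\ZZ_\alpha\neq\ZZ^\circ$, then $\HH'$ lies over $V'$. We can replace $v_d$ by $v_d-\ell$ in \eqref{bezout}, so $k^\rho\mu(\HH_\alpha)\to0$.

Suppose that $\ZZ_\alpha=\ZZ^\circ$. By \eqref{link}, the last two conditions in \eqref{limit} amount to
\begin{equation}\label{linear}
\delta\mathsf M\bar E\equiv\delta\delta'\,U(\xi)\ \ ({\rm mod}\ P^bq_1).
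\end{equation}
Near an exact disc for which $\xi$ has no zeros, the equations $\Phi(\xi(t),\cdot)=0$ define a family of submanifolds over $|t|\leq1$, which can be straightened by a holomorphic change of the variable $\eta$. Hence along $V^\circ$ the space $\HH_\alpha$ is locally the product of $V^\circ$ and a manifold. Its normal cone there is the vector bundle $\mathsf L\to V^\circ$ defined by the linear equations \eqref{linear}.

We claim that $\KK$ is the closure of $\mathsf L$. A point of $\KK$ near $\Sigma$ is the center of an arc as in the proof of Lemma \ref{degree}, along which $\xi$ generically has no zeros. Take $\zeta$ and $\tilde\eta=\eta-t^k\zeta$ from Lemma \ref{lift}. Since $2(b-a-2)\geq b$, Taylor's formula gives
\[
t^{-k}\Phi(\xi,\eta)=d_\eta\Phi(\xi,\tilde\eta)\zeta+\pi^{2i}U_1(\xi)
\]
for some $U_1$. Therefore $\pi^{-i}(d_\eta\Phi^{\sN}(\xi,\tilde\eta)\zeta,\ \Psi,\ U-\pi^{2i}U_1)$ defines an arc over $\tilde\eta$, with the same center, whose generic point lies in $\mathsf L$. This proves the claim.

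In particular the variety $\KK$ does not depend on $k$. Only the weights of the fiber coordinates do, and they are $k+O(1)$. The bundle $\mathsf L$ has rank $\rho$ and extends to the closure of its graph in a Grassmann bundle over $V$. The total space of the extension maps properly and birationally to $\KK$, and its Euler class on the fixed locus is $k^\rho(1+O(1/k))$. Part b) follows.
\qed

\section{Proof of Theorem \ref{t2}}\label{global}

\subsection{An effective cycle}
Let $A$ be a large integer. Put $k=\kappa A$, $D=2k$, and $D'=\kappa'A$. We consider the vector space of polynomials
\[
\deg\xi\leq A,\quad\deg\eta\leq D,\ \ \eta(0)=\eta_0,\quad
\deg U\leq D',\quad\deg\Psi\leq D'+bA .
\]
The integer $\kappa$ is fixed so that $k\geq\max(3aA,bA,m)$ for all $d\leq A$. The integer $\kappa'\geq b$ is fixed so that $\deg\Phi(\xi,\eta)\leq D'$. The charge and the rotation of $t$ define an action of a two-dimensional torus. With equivariant parameters $(h,1)$, the weights are
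\[
\xi_j:\ h+j,\quad g_j,y_j:\ j,\quad p_j:\ j-h,\quad
\Psi_j:\ ah+k+j,\quad U_j:\ (a-b)h+k+j .
\]
All of them are positive for $0<h<1$.

For $\lambda\neq0$ let $\mathcal Y_\lambda$ be the closure of the locus
\begin{equation}\label{Y}
\xi(0)\neq0,\quad[\xi(0)]\in F,\quad\Phi(\xi,\eta)=t^k\big(\lambda\Psi+U(\xi)\big).
\end{equation}
The equation says that $\Phi\equiv0$ mod $t^k$ and determines $\Psi$. So \eqref{Y} is an iterated affine bundle over the punctured cone of $F$. Let $\HH$ be the effective cycle obtained from $\lim_{\lambda\to0}\mathcal Y_\lambda$ by {\em discarding the components contained in $\{\xi(0)=0\}$}.

If an invariant effective cycle $Z$ degenerates to $\sum m_I\CC^I$, then its equivariant multiplicity at the origin is
\[
\vol_Z(h)=\sum_Im_I\prod_{i\in I}w_i(h)^{-1},
\]
where $w_i$ are the weights. Each $w_i^{-1}$ is, for $0<h<1$, the Laplace transform of a positive measure on $\mathbb{R}$. Hence so is $\vol_Z$. The density of this measure at $T>0$ is
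\begin{equation}\label{positive}
\sum_{\operatorname{Re}h\leq0}\operatorname{Res}\ e^{Th}\vol_Z(h)\ \geq\ 0 .
\end{equation}
We apply this to $\HH$ and to its intersection with a general hyperplane $\sigma(\xi(0))=0$. The intersection is proper by the definition of $\HH$, and its multiplicity is $h\vol_{\HH}(h)$.

For $0\leq d\leq A$, let $\mu_d$ be the class $\mu$ of $(\HH\cap\{\xi_d\neq0\})/\CC^*$ along the fixed locus where $\xi_d$ is the only non-zero coordinate. As $k>ad$, this locus lies in $X_o$. For every entire function $\varphi$ we have
\begin{equation}\label{residue}
\operatorname{Res}_{h=-d}\ \varphi(h)\vol_{\HH}(h)=\int_{\mu_d}\varphi(H-d).
\end{equation}
Indeed, both sides are invariant under degeneration, and they agree for coordinate subspaces.

\subsection{Factorization}
On $\{\xi(0)\neq0\}$ nothing was discarded, so $\mu_0$ can be computed from $\mathcal Y_1$. We get $\mu_0=[F]/e(\sE_0)$, where
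\[
\sE_0=\sum_{j=1}^A\OO(1)^Nz^j+\sum_{j=1}^D\sT z^j+\sum_{j=k}^D\sN z^j+\sum_{j=0}^{D'}\sU z^{k+j}.
\]

\begin{proposition}\label{factor}
If $1\leq d\leq A$, then $\mu_d=\mu(\HH_d)/e(\sE_d)$, where
\begin{align*}
\sE_d={}&\sum_{j=1}^{A-d}\OO(1)^Nz^j+\sum_{m<j\leq D}\sT z^j+\sum_{k+m-ad<j\leq D}\sN z^j\\
&+\sum_{j=1}^d\OO(-1)z^{D+j}+\sum_{j=bd}^{D'}\sU z^{k+j+(b-a)d}.
\end{align*}
Moreover, $\dim\HH_d+\rk\sE_d=\dim\Sigma+\rk\sE_0$.
\end{proposition}
\proof
Let us add the parameter $\sigma$ and work near $\Sigma$. We have $\sigma(\xi)=PP_\infty$, where $P$ is monic of degree $d$ with zeros near $0$, and $P_\infty$ is a section of $\OO_{\PP^1}(A-d)$ with zeros near $\infty$. Let us regard the equation in \eqref{Y} as an identity of sections of $\OO_{\PP^1}(k+D'+bA)$. It can be solved, uniquely, for the coefficient of $\sigma^b$ in $U$ if and only if it holds modulo $t^kP^b$ and modulo $P_\infty^b$. We eliminate this coefficient and allow different parameters in the two congruences:
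\begin{equation}\label{two}
\Phi\equiv t^k(\lambda\Psi+U(\xi))\ \ ({\rm mod}\ t^kP^b),\qquad
\Phi\equiv t^k(\lambda'\Psi+U(\xi))\ \ ({\rm mod}\ P_\infty^b).
\end{equation}

We claim that the two congruences involve independent variables. On $|t|\leq1$ write $\xi/\sigma(\xi)=\xi'/P+\varphi(t)$, where $\deg\xi'<d$ and $\varphi$ is holomorphic. Put
\[
\xi^0=P_\infty(0)\big(\xi'+P\varphi(0)\big),\qquad
\gamma=\frac{P_\infty}{P_\infty(0)}\big(1+(\varphi-\varphi(0))\otimes\sigma\big).
\]
Then $\xi=\gamma\xi^0$, $\deg\xi^0=d$, $\gamma(0)=1$, and $\sigma\gamma$ is proportional to $\sigma$. The first congruence and the condition $[\xi(0)]\in F$ are exactly \eqref{local} for the data
\begin{equation}\label{data}
\sigma,\quad\xi^0,\quad(g\gamma,y,p)\ {\rm mod}\ t^kP^b,\quad(\Psi,U\circ\gamma)\ {\rm mod}\ P^b .
\end{equation}
In the same way, locally on $\Sigma$, we write $t^{-A}\xi=\gamma_\infty\xi^\infty$ on $|t|\geq1$. Here $\gamma_\infty$ is invertible, $\sigma\gamma_\infty$ is proportional to the first coordinate, the first entry of $\xi^\infty$ is a monic polynomial in $t^{-1}$ of degree $A-d$, and the other entries have smaller degree. The second congruence is a condition on $\xi^\infty$ and on the classes of $(g\gamma_\infty,y,p)$, $\Psi$, and $U\circ\gamma_\infty$ modulo $P_\infty^b$. For fixed $\sigma$, the map $\xi\mapsto(\xi^0,\xi^\infty)$ is a local isomorphism, because its differential separates the coefficients $\xi_j$ with $j\leq d$ and $j>d$. Since $D\geq k+bA$ and $D'\geq bA$, the Chinese remainder theorem shows that the map to the product of the two spaces of data is a submersion.

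Thus \eqref{two} is the smooth pullback of the product of two one-parameter families. Its limit along $\lambda=\lambda'$ is the product of the two limits. Since $\sigma$ is a free parameter, discarding the components in $\{\xi(0)=0\}$ is the same as discarding those in $\{P(0)=0\}$, and this affects only the first factor. Hence $\HH$ is the fiber at $\lambda'=0$ of a flat family, and $\mu_d$ can be computed at $\lambda'=1$.

For $\lambda'=1$ the second congruence determines $\Psi$ mod $P_\infty^b$. The multiples of $\sigma(\xi)^b$ in $\Psi$ are free, and they form the same equivariant bundle as the eliminated coefficient of $U$. So we are left with the closure of \eqref{limit}, for the data \eqref{data}, in the space with coordinates $\sigma,\xi,\eta,U$, and $\Psi$ mod $P^b$.

The locus $\Phi^{\sN}\equiv0$ mod $t^k$ in this space is obtained from $\{\xi_j\}_{j>d}\times\mathcal D^k\times\{(\Psi,U)\}$ by imposing $\deg\eta\leq D$. To first order, $(\eta_T',E')\mapsto\eta$ is an isomorphism in all weights $>k+m-ad$. By Lemma \ref{product} and the implicit function theorem, the locus is smooth over $B^k\times\{(\Psi,U)\ {\rm mod}\ P^b\}$. The relative tangent bundle consists of $\xi_j$ $(j>d)$, the quotient of $U$ by $P^b$, and the modes of $(\eta_T',E')$ with $\deg\eta\leq D$. This is $\sE_d$, and our cycle is the pullback of $\HH_d$. Comparing dimensions we get the last statement.
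\qed

\subsection{Passing to the limit}
Let $\nu_A>0$ be the degree-0 part of $1/e(\sE_0)$, and put
\[
\Omega=k^\ell\,(A/k)^N\,(D/k)^{-1}\,(1+D'/k)^{-(b-a)\rk\sU}.
\]
Note that $\Omega$ is a constant multiple of $k^\ell$, so it tends to infinity with $A$. Using $\prod_{j=1}^J\frac{j}{j+x}\sim\Gamma(1+x)J^{-x}$, formula \eqref{T}, and $c_1(X)=\ell H$, we get
\begin{equation}\label{gamma}
\frac{\Omega^H}{\nu_A\,e(\sE_0)}\ \longrightarrow\ \widehat\Gamma_X,\quad A\to\infty .
\end{equation}

For $1\leq d\leq A$ put $\mathsf R_d=\sE_0-\sE_d-\sum_{j=1}^m\sT z^j$. Explicitly,
\begin{align*}
\mathsf R_d={}&\sum_{A-d<j\leq A}\OO(1)^Nz^j+\sum_{j=0}^{m-ad}\sN z^{k+j}+\sum_{0\leq j<(2b-a)d}\sU z^{k+j}\\
&-\sum_{j=1}^d\OO(-1)z^{D+j}-\sum_{j=1}^{(b-a)d}\sU z^{k+D'+j}.
\end{align*}
By Proposition \ref{factor} its rank is $\rho+\ell d$. Hence $\|e(\mathsf R_d)\|\leq C^dk^{\rho+\ell d}$, while $e(\mathsf R_d)=k^\rho\Omega^d(1+o(1))$ for fixed $d$. Since
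\[
e(\sE_0)\mu_d=e(\mathsf R_d)\,\mu(\HH_d)\prod_{j=1}^me(\sT z^j),
\]
Propositions \ref{exact} and \ref{approx} give
\begin{equation}\label{dominated}
\|\Omega^{-d}e(\sE_0)\mu_d\|\leq C^dd^{-\ell d},\qquad
\lim_{A\to\infty}\Omega^{-d}e(\sE_0)\mu_d=I_d .
\end{equation}
In particular \eqref{Z} converges locally uniformly in $\tau\in\CC$.

Let us fix $\tau\in\mathbb{R}$ and put $T=\tau+\log\Omega$, which is positive for large $A$. By \eqref{residue}, \eqref{gamma}, \eqref{dominated}, and dominated convergence,
\[
\frac1{\nu_A}\sum_{d=0}^A\operatorname{Res}_{h=-d}\ h^je^{Th}\vol_{\HH}(h)\ \longrightarrow\ \partial_\tau^jZ_F(\tau),\quad j=0,1 .
\]
In view of \eqref{positive}, we just need to show that the other poles in $\operatorname{Re}h\leq0$ contribute $o(\nu_A)$.

These poles come from $\Psi$ and lie in a segment $[-CA,-3A]$. Let us surround the segment by a rectangle at distance $A$. On the rectangle $\operatorname{Re}h\leq-2A$ and $|w_i(h)|\geq w_i(1/2)/C$ for all weights. There are $O(A)$ coordinates, so
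\[
|\vol_{\HH}(h)|\leq C^A\vol_{\HH}(1/2)\leq C^A\vol_{\mathcal Y_1}(1/2).
\]
After eliminating $\Psi$, the variety $\mathcal Y_1$ is a component of the expected dimension of the zero locus of the following functions: $N-1-\dim F$ fixed forms in $\xi(0)$, and the coefficients of $t,\dots,t^{k-1}$ in $\rk\sN$ general linear combinations of the $\Phi_i$. A proper intersection with a hypersurface multiplies $\vol$ by the weight of its equation, and discarding components decreases $\vol(1/2)$. Therefore $\vol_{\mathcal Y_1}(1/2)\leq C^A\nu_A$. The integral over the rectangle is then bounded by $C^Ae^{-2AT}\nu_A$. This is $o(\nu_A)$, because $T\to\infty$.
\qed

\section{Proof of Theorem \ref{t1} and its corollaries}

\subsection{Birational contractions}
By Theorem \ref{t2}, the function $Z_F$ is bounded as $\tau\to-\infty$. A finite sum $\sum_{d\geq0}e^{-d\tau}p_d(\tau)$, where $p_d$ are polynomials, has this property only if $p_0$ is constant and the other $p_d$ vanish. In \eqref{Z} we have $\deg p_0=\dim F\geq1$. So infinitely many terms are non-zero, which proves part b).

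Suppose that $\langle\alpha,\gamma\psi^j\rangle_{0,2,d}=0$ for some $j$, all $d\geq1$, and all algebraic classes $\alpha,\gamma$. The divisor equation and the topological recursion relation give
\[
d\,\langle\alpha,\gamma\psi^{j+1}\rangle_{0,2,d}+\langle\alpha,H\gamma\,\psi^j\rangle_{0,2,d}
=\sum_{0\leq d'<d}\langle(H*\alpha)_{d'},\gamma\psi^j\rangle_{0,2,d-d'},
\]
where $(H*\alpha)_{d'}$ is the degree-$d'$ term of the quantum cup product, an algebraic class. Only degrees on $R$ occur, because $R$ is extremal. Hence the vanishing holds for $j+1$. If it held for $j=0$, this would contradict part b). Part a) follows.

\subsection{Contractions of fiber type}
For the sake of completeness we recall the argument of \cite{Ko,Ru2}. The general fiber of $f$ is Fano. Let $d$ be the least degree of a contracted rational curve through a very general point $x$. Every stable map of degree $d$ through $x$ has a single non-constant component, which is free. So $\ev_1^{-1}(x)\subset X_{0,2,d}$ is unobstructed, of dimension $\ell d-1$. By bend and break, $\ev_2$ is generically finite on it. Hence $\langle[x],H^{\ell d-1}\rangle_{0,2,d}>0$.
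\qed

\subsection{Proof of Corollary \ref{c1}}
A class with a non-zero invariant is effective. Conversely, if $\omega+tK_X$ is not nef, then by the cone theorem it is negative on a $K_X$-negative extremal ray, and Theorem \ref{t1} applies. The Mori cone of a Fano manifold is spanned by such rays. Finally, GW invariants are invariants of symplectic deformation (see \cite{Si}).
\qed

\subsection{Proof of Corollary \ref{c2}}
Let $j\geq2$ and $d\geq1$. Tonita's virtual Kawasaki formula \cite{To} expresses $\langle E_1,\dots,E_j\rangle^K_{0,j,d}$ as a sum, over the components of the inertia stack, of virtual integrals of $\prod\ev_i^*\operatorname{ch}(E_i)$ times characteristic classes. We claim that the twisted sectors have virtual dimension smaller than $n+\ell d+j-3$.

At a stable map with domain $\mathcal C$ and automorphism $\gamma\neq1$, the virtual dimension is $n+\ell d'+\varepsilon$. Here $d'<d$ is the degree of the induced map from $\mathcal C/\gamma$, and $\varepsilon$ is the dimension of the smooth stack of deformations of the pointed curve with its automorphism. Let us compute $\varepsilon$ at a general point of that stack. A component of $\mathcal C/\gamma$ with $i$ special points contributes $i-3$, plus the number of its branch points that are not special. This number is at most $1$, because the special point leading to the first marked point is fixed by the stabilizer of the component. It is $0$ for the component carrying the first marked point, which has a second fixed special point. If there are $c$ components, we get $\varepsilon\leq j+2(c-1)-2c-1=j-3$. This proves the claim.

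Therefore, when the codimensions of the insertions add up to at least $n+\ell d+j-3$, the K-theoretic invariant equals the cohomological one. In particular
\[
\langle\OO_{Z_1},\OO_{Z_2}\rangle^K_{0,2,d}=\langle[Z_1],[Z_2]\rangle_{0,2,d}\neq0,
\]
so the restriction of $G$ to $R$ depends on the Novikov variable. Suppose that the restriction of $\bullet$ at the origin were the tensor product. The identity $G(E_1\bullet E_2,E_3)=\langle E_1,E_2,E_3\rangle^K$ would give
\[
\langle\OO_H,\OO_{Z_1},\OO_{Z_2}\rangle^K_{0,3,d}
=\langle\OO_H\cdot\OO_{Z_1},\OO_{Z_2}\rangle^K_{0,2,d}.
\]
The left side is $d\,\langle[Z_1],[Z_2]\rangle_{0,2,d}\neq0$, while the right side vanishes for dimension reasons. This contradiction completes the proof.
\qed

\end{document}
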